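\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ep}{\epsilon}
\newcommand{\nb}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Quasisymmetric Koebe uniformization in arbitrary connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

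\begin{abstract}
We characterize the metric spaces that are quasisymmetrically equivalent to circle domains, among all metric spaces homeomorphic to a domain in $\Sp$. Nothing is assumed about the measure of the space, the number of its boundary components, or their separation. The same conditions characterize the quasisymmetric images of round Sierpi\'nski carpets. As a consequence, we remove the countability and finite rank hypotheses from a theorem of Merenkov and Wildrick, and we weaken their summability hypothesis to a packing condition that is necessary in Loewner spaces.
\end{abstract}

\maketitle

\section{Introduction}

A uniformization theorem replaces a surface by a canonical model. For domains in the sphere $\Sp$ the preferred models are the \emph{circle domains}, whose complementary components are points and closed round disks. Koebe proved that every finitely connected domain is conformally equivalent to a circle domain. He and Schramm \cite{HS} extended this to countable connectivity, and a proof of the general case has recently been announced \cite{OAI}.

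When a surface carries only a metric, the role of conformal maps is played by quasisymmetric ones. An embedding $f$ of metric spaces is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
$$d(x,y)\le t\,d(x,z)\quad\text{implies}\quad d(f(x),f(y))\le \eta(t)\,d(f(x),f(z)).$$
Bonk and Kleiner \cite{BK} proved that an Ahlfors $2$-regular metric sphere is quasisymmetrically equivalent to $\Sp$ exactly when it is linearly locally connected (LLC). This paper concerns the corresponding problem for circle domains.

Let $X$ be a metric space homeomorphic to a domain in $\Sp$, let $Z$ be its completion, and let $\partial X=Z\setminus X$. A \emph{hole} is a component of $\partial X$ with more than one point. The holes are \emph{uniformly relatively separated} if the relative distance
$$\Delta(K,L)=\frac{\dist(K,L)}{\min\{\diam K,\diam L\}}$$
of distinct holes is bounded away from zero. Our starting point is the following result \cite[Theorem 1.4]{MW}. In it, ALLC stands for annular linear local connectedness; see Section \ref{notation}.

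\begin{theorem}[Merenkov--Wildrick]\label{MWthm}
Suppose that $X$ is Ahlfors $2$-regular, that the closure of the set of holes in the space of boundary components is countable and of finite rank, and that
\begin{equation}\label{MWsum}
\sum_{k\ge0}4^{-k}\sup_{x,r}\#\{K: K\cap B(x,r)\ne\emptyset,\ 2^{-k}r<\diam K\le2^{1-k}r\}<\infty .
\end{equation}
Then $X$ is quasisymmetrically equivalent to a circle domain with uniformly relatively separated circles if and only if $Z$ is compact, $X$ is ALLC, and the holes are uniformly relatively separated.
\end{theorem}

Merenkov and Wildrick showed that \eqref{MWsum} cannot simply be dropped. They asked for a quasisymmetrically invariant substitute, whether the rank hypothesis is needed, and whether one can uniformize onto \emph{all} circle domains. Rajala and Rasimus \cite{RR} removed Ahlfors regularity in the finitely connected case. The strongest result we know of in infinite connectivity is that of \cite{HR}, which uses a lower bound for Schramm's transboundary modulus \cite{Sch}.

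\begin{theorem}[Hakobyan--Rehmert]\label{HRthm}
Suppose that $X$ is Ahlfors $2$-regular and countably connected. Then $X$ is quasisymmetrically equivalent to a circle domain with uniformly relatively separated circles if and only if $Z$ is compact and $X$ is of bounded turning and $2$-transboundary Loewner.
\end{theorem}

For subsets of $\Sp$ more is known. Bonk \cite{Bonk} mapped uniformly relatively separated uniform quasicircles to round circles, and Ntalampekos \cite{N1,N2} replaced separation by a necessary and sufficient condition on pairs of curves. These theorems start from a given embedding in the sphere.

We solve the metric problem with no standing hypothesis. Two definitions are needed. The first is a discrete transboundary capacity. For $\ep>0$ and $u\colon Z\to[0,1]$ put
$$\cE_\ep(u)=\sup_V\sum_{v\in V}\big(\osc_{B(v,\ep)}u\big)^2+\sum_{\diam K>\ep}\big(\osc_Ku\big)^2,$$
where $V$ ranges over the $\ep$-separated subsets of $Z$ and $K$ over the holes. Define
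$$\capa(x,r)=\limsup_{\ep\to0}\ \inf\{\cE_\ep(u): u=1\text{ on }B(x,r),\ u=0\text{ off }B(x,2r)\}.$$

The second definition measures the length of the channel between two distinct holes $K$ and $L$, in units of its width. Call a set $Y\subseteq Z$ \emph{$(K,L)$-small} if $\Delta(Y,K)\ge1$ or $\Delta(Y,L)\ge1$. Let $N_{K,L}(S)$ be the least number of $(K,L)$-small sets that cover $S$. The \emph{channel condition} asks for a constant $C$ such that
\begin{equation}\label{channel}
\min\{N_{K,L}(B(x,r)),\,N_{K,L}(Z\setminus B(x,2r))\}\le C\,N_{K,L}(F)
\end{equation}
for all distinct holes $K,L$, all $x\in Z$ and $r>0$, and all continua $F\subseteq B(x,4r)$ with $\diam F\ge r/4$. This is a doubling condition for $N_{K,L}$ that treats the inside and the outside of a ball alike. In a doubling space it is automatic when the holes are uniformly relatively separated.

\begin{theorem}\label{main}
Let $X$ be any metric space homeomorphic to a domain in $\Sp$. Then $X$ is quasisymmetrically equivalent to a circle domain if and only if
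\begin{enumerate}
\item\label{c1} $X$ is bounded, doubling, and LLC,
\item\label{c2} $\sup\{\capa(x,r):x\in Z,\ r>0\}<\infty$,
\item\label{c3} the channel condition holds.
\end{enumerate}
The distortion function and the constants in \eqref{c1}--\eqref{c3} depend only on each other.
\end{theorem}

The same proof handles \emph{carpets}, that is, metric spaces homeomorphic to the Sierpi\'nski carpet. The holes of a carpet are its peripheral circles, and a carpet in $\Sp$ is \emph{round} if they are round circles.

\begin{theorem}\label{carpet}
A carpet $Z$ is quasisymmetrically equivalent to a round carpet if and only if it is doubling and LLC and satisfies \eqref{c2} and \eqref{c3}, quantitatively.
\end{theorem}

Condition \eqref{c2} is the only one that is not purely geometric. It can be verified under the \emph{packing condition}
\begin{equation}\label{packing}
\sum_{K\subseteq B(x,r)}(\diam K)^2\le Cr^2\qquad\text{for all }x\in Z,\ r>0.
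\end{equation}
This is weaker than \eqref{MWsum}, in which the supremum is taken inside the sum. We call a space \emph{$2$-homogeneous} if every ball of radius $R$ is covered by $C(R/r)^2$ balls of radius $r$, for all $r\le R$. Ahlfors $2$-regular spaces are $2$-homogeneous. Every circle domain is $2$-homogeneous and satisfies \eqref{packing}.

\begin{theorem}\label{geometric}
Let $X$ be a $2$-homogeneous metric space that is homeomorphic to a domain in $\Sp$ and satisfies \eqref{packing}. Then, quantitatively:
\begin{itemize}
\item[(a)] $X$ is quasisymmetrically equivalent to a circle domain if and only if it is bounded and LLC and satisfies the channel condition;
\item[(b)] $X$ is quasisymmetrically equivalent to a circle domain with uniformly relatively separated circles if and only if it is bounded and ALLC.
\end{itemize}
Statement (a) also holds for carpets, with round carpets as the models.
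\end{theorem}

Part (b) is Theorem \ref{MWthm} with the countability, rank, and separation conditions deleted and the other two hypotheses weakened. It answers Question 13.1 of \cite{MW}, and part (a) answers the first part of Question 13.3. We also answer Question 13.2 for spaces with compact completion: ALLC forces separation. (We use the numbering of the 2011 preprint of \cite{MW}.) For carpets of dimension less than two, earlier uniformization results are due to Bonk and Kleiner (see \cite{ICM}) and Ha\"issinsky \cite{Hai}. Hakobyan and Li \cite{HL} settled the embedding problem for dyadic slit carpets.

In the presence of the Loewner property, the packing condition is exactly what is needed.

\begin{theorem}\label{loewner}
Suppose that $Z$ is Ahlfors $2$-regular and $2$-Loewner. If $X$ is quasisymmetrically equivalent to a circle domain, or $Z$ to a round carpet, then \eqref{packing} holds.
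\end{theorem}

We now describe the proof of Theorem \ref{main} and the sources of its ideas. Sections \ref{notation} and \ref{channels} collect topological facts, and Section \ref{necessity} proves necessity. For sufficiency we do not fill in the holes, and we do not map $X$ conformally. In Section \ref{approx} we collapse the holes to points, cut the resulting sphere into finitely many connected pieces, and apply Koebe's finitely connected theorem to the thin gap between the pieces. Sections \ref{ring} and \ref{estimate} bound the distortion of cross-ratios under these approximate maps, and Section \ref{assembly} passes to the limit. Section \ref{sharp} proves Theorem \ref{loewner}, and Section \ref{questions} lists what remains open.

Asymptotic bounds on the discrete modulus of annuli were used for spheres by Cannon \cite{Can} and by Bonk and Kleiner \cite[Theorem 11.1]{BK}, and the overall scheme follows the latter paper. Shrinking the gaps of a circle domain is the idea of Koebe's proof of the circle packing theorem \cite{Koe}. Discarding a few large holes before estimating transboundary modulus is due to Bonk \cite{Bonk}. The special role of pairs of holes appears in \cite{HR,N1}. The channel condition is an intrinsic analogue of Ntalampekos's condition on the relative hyperbolic metric \cite{N2}.

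\section{Notation and basic results}\label{notation}

\subsection{Metric spaces}
We write $\nb_\ep(S)$ for the open $\ep$-neighborhood of $S$, and we set $\Delta(Y,Y')=\infty$ if one of the sets is a point. The sphere has the chordal metric. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on the \emph{data}, that is, on the constants in the hypotheses.

A space is \emph{doubling} if every ball is covered by a bounded number of balls of half the radius. It is \emph{$\lambda$-LLC} if any two points of a ball $B(a,r)$ lie in a continuum in $B(a,\lambda r)$, and any two points outside $B(a,r)$ lie in a continuum outside $B(a,r/\lambda)$. It is \emph{$\lambda$-ALLC} if any two points of an annulus $\{r<d(a,\cdot)<R\}$ lie in a continuum in $\{r/\lambda<d(a,\cdot)<\lambda R\}$. These properties, boundedness, and uniform relative separation are quasisymmetrically invariant, and quasisymmetric maps extend to completions; see \cite[Chapter 10]{Hei} and \cite{MW}.

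For sets $Y,Y'$ at positive distance, define
$$\cro(Y,Y')=\sup\left\{\frac{d(p,p')\,d(q,q')}{d(p,q)\,d(p',q')}: p,p'\in Y,\ q,q'\in Y'\right\}.$$
This quantity is M\"obius invariant in $\Sp$. If both sets have more than one point and $\Delta=\Delta(Y,Y')$, then
\begin{equation}\label{cr}
\frac1{4\Delta(1+\Delta)}\le\cro(Y,Y')\le\frac2\Delta+\frac1{\Delta^2}.
\end{equation}
For the upper bound, assume $\diam Y\le\diam Y'$ and use $d(q,q')\le d(q,p)+\diam Y+d(p',q')$. For the lower bound, let $p,q$ nearly realize the distance, and let $p',q'$ be nearly half a diameter away from them.

A quasisymmetric map and its inverse are \emph{quasi-M\"obius}: they change cross-ratios by a controlled homeomorphism of $[0,\infty)$ \cite{Vai}. By \eqref{cr}, quasi-M\"obius maps distort relative distances in a controlled way.

We often use the following fact. If a connected set is covered by finitely many open sets, then the oscillation of a function on it is at most the sum of the oscillations on the covering sets.

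\subsection{Domains and carpets}
We treat both cases at once. A \emph{planar pair} $(Z,X)$ consists of a compact doubling metric space $Z$ and a dense subset $X$ with the following properties.
\begin{itemize}
\item[(A)] There is a continuous surjection $h\colon Z\to\Sp$ whose fibers are points or Jordan curves. The latter, called holes, do not meet $X$.
\item[(B)] There is $\lambda\ge1$ such that any two points of $B(a,r)$ are joined by a path in $B(a,\lambda r)$, and any two points outside $B(a,r)$ are joined by a path outside $B(a,r/\lambda)$. In both cases the path lies in $X$, except possibly for its endpoints.
\end{itemize}
The map $h$ is closed and has connected fibers, so preimages of continua are continua.

Suppose that $X$ is homeomorphic to a domain in $\Sp$ and satisfies \eqref{c1}. Its completion $Z$ is then compact, and $(Z,X)$ is a planar pair, quantitatively, by three results of \cite{MW}. Proposition 3.3 there gives (B). Corollary 5.6 gives a continuous surjection $h\colon Z\to\Sp$ that collapses the components of $\partial X$ to distinct points and maps $X$ homeomorphically onto a domain with totally disconnected complement. Theorem 1.7 states that the holes are Jordan curves.

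For a carpet $Z$, we let $X$ be the set of points that lie on no peripheral circle.

\begin{lemma}\label{roundLLC}
Let $X$ be a circle domain, or the subset of a round carpet just described, and let $B$ be an open round disk. Any two points of $\ovl X\cap B$ are joined by a path in $B$ that lies in $X$ except possibly for its endpoints. In particular, circle domains and round carpets are $2$-LLC.
\end{lemma}

\begin{proof}
The holes bound disjoint closed disks $D_i$ that miss $X$, and only finitely many of these exceed any given diameter. By Moore's theorem \cite{Moore}, there is a continuous surjection $g\colon\Sp\to\Sp$ whose non-trivial fibers are the $D_i$.

Let $x,y\in X\cap B$, and take a smaller concentric disk $B'$ containing them. Only finitely many $D_i$ meet both $B'$ and $\Sp\setminus B$, and removing them leaves $B'$ connected. So $g(x)$ and $g(y)$ lie in one component $W$ of the open set $\Sp\setminus g(\Sp\setminus B)$. The complement of $g(X)$ is either countable, or closed and totally disconnected. In both cases $W\cap g(X)$ is path connected; for the second case see \cite[Theorem IV.4]{HW}. Since $g|_X$ is an embedding, $X\cap B$ is path connected. A point of $\ovl X\cap B$ is reached by concatenating paths in disks that shrink to it.
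\end{proof}

Every carpet $Z$ is homeomorphic to a round one \cite{Why}, so the map $g$ above gives (A). Chaining small disks in the round model shows that any two points of a connected open set $O\subseteq Z$ are joined by a path in $O$ with interior in $X$. If $Z$ is LLC, we apply this to components of balls and of complements of closed balls, and obtain (B). Thus a doubling LLC carpet also gives a planar pair, quantitatively.

\section{Channels}\label{channels}

In this section $(Z,X)$ is a planar pair. Given distinct holes $K$ and $L$, we write $N=N_{K,L}$, say \emph{small} for $(K,L)$-small, and set
$$w(z)=\max\{\dist(z,K),\dist(z,L)\}.$$
This function is positive and $1$-Lipschitz. Two facts follow directly from the definitions:
\begin{itemize}
\item[(S1)] the ball $B(z,w(z)/3)$ is small;
\item[(S2)] if $w(z)<\min\{\diam K,\diam L\}$, then every small set containing $z$ has diameter at most $w(z)$.
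\end{itemize}
By (S1) and compactness, $N$ is finite. We say that a hole \emph{spans} the interval $[s,t]$ about $x$ if it meets both $\ovl B(x,s)$ and $Z\setminus B(x,t)$.

\begin{lemma}\label{three}
Assume the channel condition. There is $\Lambda\ge1$, depending only on the data, such that at most two holes span any interval $[r,\Lambda r]$ about any point. Consequently, for $a\ge1$, the number of holes of diameter greater than $r$ that meet a ball of radius $ar$ is bounded in terms of $a$ and the data.
\end{lemma}

\begin{proof}
Let $\Lambda=4^{2k+2}$, with $k$ to be chosen, and suppose that three holes $K,L,K'$ span $[r,\Lambda r]$ about $x$. Put $s_j=4^jr$, and choose points $z_j$ with $d(x,z_j)=s_j$ for $0\le j\le2k+2$. For $j\le2k+1$ we have $w(z_j)\le2s_j<\min\{\diam K,\diam L\}$. By (S2), no small set contains two of the $z_j$. So for $j\in\{k,k+1,k+2\}$, both $N(B(x,s_j))$ and $N(Z\setminus B(x,2s_j))$ are at least $k$.

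For each such $j$, take an arc $F\subseteq K'\cap\{s_j\le d(x,\cdot)\le\frac32s_j\}$ of diameter at least $s_j/2$. By \eqref{channel}, $N(F)\gtrsim k$. If $w\ge s_j/(4\lambda)$ on $F$, then (S1) and doubling give $N(F)\lesssim1$. Hence, if $k$ is large, there is $y_j\in F$ such that all three holes meet $B(y_j,s_j/(4\lambda))$. By (B), some point of $X$ is joined to all three holes by paths in $B(y_j,s_j/4)$ with interiors in $X$.

The image of these paths under $h$ contains a tripod with endpoints $h(K)$, $h(L)$, $h(K')$. The three balls $B(y_j,s_j/4)$ are disjoint, so the three tripods meet only at their endpoints. They form a copy of the graph $K_{3,3}$ in $\Sp$, which is impossible.

For the last statement, cover the ball by boundedly many balls of radius $r/(2\Lambda)$. Each of these meets at most two of the holes in question.
\end{proof}

\begin{lemma}\label{sepchannel}
If the holes are uniformly relatively separated, then the channel condition holds, quantitatively.
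\end{lemma}

\begin{proof}
Let $m=\diam K\le\diam L$. The set $\{\dist(\cdot,K)\ge m\}$ is small. Its complement has diameter at most $3m$, and $w\ge\dist(K,L)/2\gtrsim m$ there. By (S1) and doubling, $N(Z)\lesssim1$.
\end{proof}

\begin{proposition}\label{ALLCsep}
Let $X$ be an ALLC metric space that is homeomorphic to a domain in $\Sp$ and has compact completion. Then its holes are uniformly relatively separated, quantitatively.
\end{proposition}

\begin{proof}
Let $\lambda_0$ be the ALLC constant. The space $X$ is LLC \cite[Lemma 3.5]{MW}, so (A) and (B) hold; the results quoted for them do not use doubling. Let $\delta=\dist(K,L)$ and $m=\min\{\diam K,\diam L\}$, and choose $x\in X$ so that both holes meet $B(x,2\delta)$. There are arcs $\alpha\subseteq B(x,2\lambda\delta)$ and $\beta\subseteq Z\setminus B(x,m/(3\lambda))$ from $K$ to $L$, with interiors in $X$. If $m/\delta$ is large, we may pick $s$ with $2\lambda\delta<s/(2\lambda_0)$ and $2\lambda_0s<m/(3\lambda)$.

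Then $h(\alpha\cup\beta)$ is a Jordan curve. Let $G$ be either of its complementary domains. The set $G\cap h(X)$ is connected and dense in $G$, so its preimage is connected and accumulates at both $\alpha$ and $\beta$. The preimage therefore contains a point at distance $s$ from $x$. The two points found in this way cannot be joined by a continuum in $X\setminus(\alpha\cup\beta)$. This contradicts the ALLC condition for the annulus $\{s/2<d(x,\cdot)<2s\}$.
\end{proof}

\section{Necessity of the conditions}\label{necessity}

In this section $f\colon Z\to\Sp$ is an $\eta$-quasisymmetric embedding whose image is a round carpet or the closure of a circle domain. In the second case, $f(X)$ is that domain. Condition \eqref{c1} follows from Lemma \ref{roundLLC} and invariance. The circles $f(K)$ bound disjoint closed disks whose interiors miss $f(Z)$.

\begin{lemma}\label{neccap}
For all $x\in Z$ and $r>0$ we have $\capa(x,r)\lesssim1$.
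\end{lemma}

\begin{proof}
We may assume that $B(x,2r)\ne Z$. Let $s$ be the distance between $f(B(x,r))$ and $f(Z\setminus B(x,2r))$. By quasisymmetry, $\diam f(B(x,3r))\le2\eta(4)s$. Define
$$u(z)=\max\{0,\,1-s^{-1}\dist(f(z),f(B(x,r)))\}.$$
Let $\ep<r/2$, let $V$ be $\ep$-separated, and put $\delta_v=\diam f(B(v,\ep))$. For distinct $v,v'\in V$ we have $\delta_v\le2\eta(1)|f(v)-f(v')|$. So the disks $B(f(v),\delta_v/(4\eta(1)))$ are disjoint. Those for which $B(v,\ep)$ meets $B(x,2r)$ lie in a disk of radius $\lesssim s$. Comparing areas gives $\sum_v(\osc_{B(v,\ep)}u)^2\lesssim1$.

If a hole $K$ meets $B(x,2r)$, then the disk bounded by $f(K)$ contains a round disk of diameter $\min\{s,\diam f(K)\}\ge s\osc_Ku$ that touches $f(B(x,2r))$. These disks are disjoint, and comparing areas again gives $\sum_K(\osc_Ku)^2\lesssim1$.
\end{proof}

\begin{lemma}\label{necchannel}
The channel condition holds, with a constant depending only on $\eta$.
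\end{lemma}

\begin{proof}
Compose $f$ with a M\"obius map to obtain a quasi-M\"obius map $g$ of $Z$ into a Euclidean ring $\{1\le|z|\le1+b\}$, taking $K$ and $L$ to the inner and outer circles. By \eqref{cr}, there are constants $c,C>0$ with the following properties. A set $Y$ is small if $g(Y)$ has relative distance at least $C$ from one of the two circles. Conversely, the image of a small set has relative distance at least $c$ from one of them.

Suppose first that $b>1$. The preimage of $\{|z|\ge2C+1\}$ is small. The rest of the ring is covered by boundedly many sets of diameter at most $1/(2C+2)$, and these have small preimages. So $N(Z)\lesssim1$, and \eqref{channel} follows.

Now suppose that $b\le1$. A set $Y$ is small if $\diam g(Y)\le b/(2C+2)$, and every small set has $\diam g(Y)\lesssim b$. Therefore, for every set $S$ and every continuum $F$,
$$N(S)\lesssim1+\frac{\diam g(S)}b,\qquad N(F)\gtrsim1+\frac{\diam g(F)}b.$$
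Let $F$ be as in \eqref{channel}, put $\delta=\diam g(F)$, and choose $p,q\in F$ with $d(p,q)\ge r/4$. For $y\in B(x,r)$ and $y'\notin B(x,2r)$ we have $d(p,y)\le20\,d(p,q)$ and $d(q,y')\le6\,d(y,y')$. Write $\alpha=|g(p)-g(y)|$ and $\beta=|g(q)-g(y')|$. Since $g$ is quasi-M\"obius,
$$\alpha\beta\lesssim|g(p)-g(q)|\,|g(y)-g(y')|\le\delta(\alpha+\beta+\delta).$$
Hence $\min\{\alpha,\beta\}\lesssim\delta$. As $y$ and $y'$ are arbitrary, one of the sets $g(B(x,r))$ and $g(Z\setminus B(x,2r))$ has diameter $\lesssim\delta$. This gives \eqref{channel}.
\end{proof}

\section{Approximation by finitely connected circle domains}\label{approx}

In this section and in Section \ref{estimate}, $(Z,X)$ is a planar pair satisfying \eqref{c2} and \eqref{c3}.

\begin{proposition}\label{discrete}
There is $C_0$, depending only on the data, with the following property. Let $\ep>0$, and let $V$ be a maximal $\ep$-separated subset of $Z$. Then there are a homeomorphism $\Phi$ of $\Sp$, a finite family $\cD$ of disjoint closed round disks, a Borel function $\sigma\ge0$ with $\int_{\Sp}\sigma^2\le\ep$, and distinct sets $c_D\subseteq Z$ for $D\in\cD$, called cores, as follows. Write $f_\ep=\Phi\circ h$ and $O_D=\nb_{C_0\ep}(c_D)$.
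\begin{itemize}
\item[(i)] The cores are the holes of diameter greater than $\ep$ and some of the points of $V$. The disk $D_K$ whose core is a hole $K$ contains $f_\ep(K)$.
\item[(ii)] $f_\ep^{-1}(D)\subseteq O_D$ for each $D\in\cD$.
\item[(iii)] Let $\gamma$ be a rectifiable path with $\int_\gamma\sigma\,ds<1$ and $\diam f_\ep^{-1}(\gamma)\ge2\ep$. Then $f_\ep^{-1}(\gamma)$ is covered by the sets $O_D$ with $D\cap\gamma\ne\emptyset$.
\end{itemize}
\end{proposition}

\begin{proof}
Call a hole \emph{large} if its diameter exceeds $\ep$. By Lemma \ref{three}, there are finitely many large holes. Since $h$ is closed, a Lebesgue number argument gives the following.
\begin{itemize}
\item[($*$)] If a compact set $T\subseteq\Sp$ contains the image of no large hole, then all sufficiently small subsets of $T$ have preimages of diameter less than $2\ep$.
\end{itemize}

\emph{Step 1: cells.} For the large holes $K$, choose disjoint closed polygonal disks $Q_K$ with $h(K)$ in the interior and $h^{-1}(Q_K)\subseteq\nb_\ep(K)$. By ($*$), we can triangulate the rest of $\Sp$ by geodesic triangles whose preimages have diameter less than $2\ep$. The triangles and the $Q_K$ are called \emph{cells}. Two cells are adjacent if they share an edge.

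For $v\in V$, property (B) gives a connected set $G_v$ with $B(v,\ep)\subseteq G_v\subseteq B(v,\lambda\ep)$. Let $W_v$ be the family of cells that meet $h(G_v)$. It is connected under adjacency, and every cell belongs to some $W_v$. The triangles of $W_v$ have preimages in $B(v,(\lambda+2)\ep)$. By doubling, we can color $V$ with boundedly many colors so that points of the same color are at least $2(\lambda+2)\ep$ apart. Their families $W_v$ then share no triangle.

\emph{Step 2: clusters.} We partition the cells into connected \emph{clusters}. Begin with the clusters $\{Q_K\}$, and give $\{Q_K\}$ the core $K$. Go through the colors in order, and treat each $v$ of the current color as follows. If no cell of $W_v$ has been assigned, let $W_v$ be a new cluster with core $v$. Otherwise, each connected component of the unassigned part of $W_v$ is adjacent to an assigned cell of $W_v$, and we add the component to the cluster of that cell.

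Points of the same color do not interfere with each other. During one color, the preimage of a cluster grows by distance at most $2(\lambda+2)\ep$. We identify a cluster $S$ with the union of its cells. In the end $h^{-1}(S)$ lies in the open $C_0\ep$-neighborhood $O_S$ of its core, where $C_0\lesssim1$.

\emph{Step 3: round disks.} Fix closed disks $Q'_K$ in the interior of $Q_K$, with $h(K)$ in the interior of $Q_K'$. Choose $\kappa>0$ so small that $h^{-1}(\nb_\kappa(S))\subseteq O_S$ for every cluster $S$. By ($*$), we may also require that sets of diameter at most $\kappa$ that miss all the $Q'_K$ have preimages of diameter less than $2\ep$.

In each cluster $S$, take a spanning tree of the adjacency graph. The interiors of the cells, together with the open edges that correspond to the tree, form a simply connected domain of full area in $S$. Exhaust this domain by closed Jordan regions. We obtain disjoint closed Jordan regions $J_S\subseteq S$ such that $Q'_K\subseteq J_S$ when $S$ has core $K$, and such that $U=\Sp\setminus\bigcup_SJ_S$ has area at most $\ep\kappa^2$.

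By Koebe's theorem, there is a conformal map $\Phi$ of $U$ onto a circle domain. It extends to a homeomorphism of $\Sp$ that takes each $J_S$ to a round disk $D$. We give $D$ the core of $S$. Let $\sigma=\kappa^{-1}|(\Phi^{-1})'|$ on $\Phi(U)$, with the derivative taken in the spherical metric, and let $\sigma=0$ elsewhere. Then $\int\sigma^2=\kappa^{-2}\area(U)\le\ep$, and (i) and (ii) hold.

Let $\gamma$ be as in (iii). The part of $\Phi^{-1}(\gamma)$ in $U$ has length less than $\kappa$. If $\gamma$ met no disk, then $f_\ep^{-1}(\gamma)$ would have diameter less than $2\ep$. So $\gamma$ meets a disk, and every point of $\Phi^{-1}(\gamma)$ lies within distance $\kappa$ of some $J_S$ that $\Phi^{-1}(\gamma)$ meets. This proves (iii).
\end{proof}

We fix such objects for each $\ep$. They keep their properties if $\Phi$ is followed by a M\"obius map and $\sigma$ is transformed as a conformal density. A \emph{weight} is a function $\rho\colon\cD\to[0,\infty)$.

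\begin{lemma}\label{weights}
Let $B=B(y,s)$ be a ball in $Z$. For all sufficiently small $\ep$ there is a weight $\rho_B$ such that:
\begin{itemize}
\item[(i)] $\sum_D\rho_B(D)^2\lesssim1$;
\item[(ii)] $\rho_B(D)=0$ unless $c_D$ meets $\{s/2\le d(y,\cdot)\le3s\}$;
\item[(iii)] if $\int_\gamma\sigma\,ds<1$ and $f_\ep^{-1}(\gamma)$ meets both $B$ and $Z\setminus B(y,2s)$, then $\sum_{D\cap\gamma\ne\emptyset}\rho_B(D)\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $\ep$, condition \eqref{c2} gives a function $u$ with $u=1$ on $B$, $u=0$ off $B(y,2s)$, and $\cE_\ep(u)\lesssim1$. Put $\rho_B(D)=\osc_{O_D}u$. Cores are connected, so (ii) holds once $C_0\ep<s/2$. Statement (iii) follows from Proposition \ref{discrete}(iii), because $f_\ep^{-1}(\gamma)$ is connected.

By (B), each ball $B(z,C_0\ep)$ lies in a connected set covered by the balls $B(v,\ep)$ with $v\in V\cap B(z,C_1\ep)$, where $C_1=\lambda C_0+1$. There are boundedly many such $v$. Since $\rho_B(D)\le\osc_{c_D}u+2\sup_{z\in c_D}\osc_{B(z,C_0\ep)}u$, we get
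$$\rho_B(D)^2\lesssim(\osc_{c_D}u)^2+\sum_{v\in V\cap\nb_{C_1\ep}(c_D)}(\osc_{B(v,\ep)}u)^2.$$
By doubling and Lemma \ref{three}, each $v$ is within $C_1\ep$ of boundedly many cores. Summing over $D$ gives (i).
\end{proof}

\section{Short paths in a round ring}\label{ring}

In this section $\cD$ is any finite family of disjoint closed round disks. Let $P_1$ and $P_2$ be disjoint sets, each of which is a member of $\cD$ or a point, and let $\cR=\Sp\setminus(P_1\cup P_2)$. For a Borel function $\sigma\ge0$, a weight $\rho$, and a path $\gamma$ in $\cR$, put
$$\ell(\gamma)=\int_\gamma\sigma\,ds+\sum_{D\cap\gamma\ne\emptyset}\rho(D),\qquad \mass(\sigma,\rho)=\int\sigma^2+\sum_{D\ne P_1,P_2}\rho(D)^2.$$
The next lemma is a variant of Bonk's transboundary Loewner estimate \cite{Bonk}. When the ring is thin, the loss in (i) is matched by a gain in (ii).

\begin{lemma}\label{ringlemma}
For each $\tau>0$ there is $C_\tau$ with the following property. Let $E_1,E_2\subseteq\cR$ be disjoint continua with $\cro(E_1,E_2)\ge\tau$. Then there is $q\ge1$, equal to $1$ unless both $P_i$ are disks, such that for all $\sigma$ and $\rho$:
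\begin{itemize}
\item[(i)] some rectifiable path $\gamma$ in $\cR$ from $E_1$ to $E_2$ has $\ell(\gamma)^2\le C_\tau\,q\,\mass(\sigma,\rho)$;
\item[(ii)] if $q>4$ and $j\in\{1,2\}$, then some open circular arc $\gamma$ in $\cR$ from $P_1$ to $P_2$ meets $E_j$ and has $\ell(\gamma)^2\le C_\tau\,q^{-1}\mass(\sigma,\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
Constants in this proof depend only on $\tau$. After a M\"obius map, $\cR$ is a ring centered at the origin of $\mathbb C$. We give it the flat metric $|dz|/|z|$ and transform $\sigma$ accordingly. It becomes a cylinder of circumference $2\pi$ and height $b\in(0,\infty]$. Measuring in this metric, set
$$a=\min\{1,\diam E_1,\diam E_2\},\qquad m=\min\{a,b\},\qquad q=a/m.$$

We claim that $\dist(E_1,E_2)\le ta$ for some $t=t(\tau)$. Suppose this fails for a large $t$. If $a\le t^{-1/2}$, then one continuum has diameter $a$, and the other is at distance at least $\sqrt t\,a$ from it, where $\sqrt t\,a\le1$. Their Euclidean relative distance is then $\gtrsim\sqrt t$. If $a>t^{-1/2}$, then the ranges of $\log|z|$ on the two continua are intervals at distance at least $\sqrt t-\pi$. Again the Euclidean relative distance is large. Both cases contradict \eqref{cr}.

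We may therefore choose subcontinua $E_j'\subseteq E_j$ of diameter at least $a/2$ inside a coordinate rectangle $Q=I\times J\subseteq\cR$, where $a\le|I|\lesssim a$ and $m\le|J|\lesssim m$. Here $I$ is an arc of angles, possibly the whole circle, and $J$ is an open interval of heights. If $b\le a$, then $J$ is the full range of heights.

For $D\ne P_1,P_2$ meeting $Q$, let $\delta_D=\diam(D\cap Q)\lesssim a$. The function $|z|$ varies by a bounded factor on $Q$. So $D$ contains a round disk that meets $Q$, has flat diameter $\lesssim a$, and has flat area $\gtrsim\delta_D^2$. These disks are disjoint and lie in a part of the cylinder of area $\lesssim am$. Thus
\begin{equation}\label{fat}
\area(Q)+\sum_D\delta_D^2\lesssim am.
\end{equation}

The \emph{cross} at $(\theta,s)\in Q$ is the set $(\{\theta\}\times J)\cup(I\times\{s\})$. One of the two coordinate projections of $E_j'$ has length at least $a/4$. Choose that coordinate uniformly at random in the projection, and choose the other uniformly in $I$ or $J$. The resulting cross meets $E_j'$, and each of its coordinates has probability density at most $4/m$. So it meets $D$ with probability $\lesssim\delta_D/m$, and its expected $\sigma$-length is $\lesssim m^{-1}\int_Q\sigma$. Any two crosses intersect, so a cross for $E_1'$ and a cross for $E_2'$ together contain a path from $E_1$ to $E_2$. By \eqref{fat} and the Cauchy--Schwarz inequality, some such path has
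$$\ell(\gamma)\lesssim m^{-1}(am)^{1/2}\mass(\sigma,\rho)^{1/2}.$$
This is (i).

If $q>4$, then $m=b<a/4$, so the angular projection of $E_j'$ has length at least $a/4$. Choose $\theta$ uniformly in it, and let $\gamma=\{\theta\}\times J$. The expected value of $\ell(\gamma)$ is $\lesssim a^{-1}(am)^{1/2}\mass(\sigma,\rho)^{1/2}$. This is (ii).
\end{proof}

\section{Distortion of cross-ratios}\label{estimate}

\begin{proposition}\label{key}
For each $\tau>0$ there is $\Lambda_\tau>1$, depending only on $\tau$ and the data, with the following property. Given $x\in Z$, $r>0$, and $R\ge\Lambda_\tau r$, there are a set $\cK$ of at most two holes and a number $\ep_0>0$ such that
$$\cro(f_\ep(E_1),f_\ep(E_2))<\tau$$
whenever $\ep<\ep_0$ and $E_1\subseteq X\cap B(x,r)$, $E_2\subseteq X\setminus B(x,R)$ are continua whose images miss $D_K$ for all $K\in\cK$.
\end{proposition}

\begin{proof}
Let $n\ge2$ be an integer, to be fixed at the end. Implicit constants may depend on $\tau$ and the data, but not on $n$. We apply Lemma \ref{weights} to finitely many balls, chosen independently of $\ep$, $E_1$, and $E_2$, and we take $\ep$ small enough for all of them.

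\emph{Step 1: choice of scales.} With $\Lambda$ from Lemma \ref{three}, put
$$\mu_2=\Lambda,\qquad\mu_1=(8\mu_2)^{n+1},\qquad\mu_0=(8\mu_1)^{n+1},\qquad\Lambda_\tau=(8\mu_0)^{n+1}.$$
At stage $k$ we have an interval $[\alpha,(8\mu_k)^{n+1}\alpha]\subseteq[r,R]$ and a set $\cK$ of $k$ holes that span it about $x$. We begin with $k=0$ and $\alpha=r$. If a hole outside $\cK$ spans a subinterval whose endpoints have ratio $\mu_k$, we add that hole to $\cK$ and pass to stage $k+1$ with that subinterval. By Lemma \ref{three}, this stops at some $k\le2$. For $1\le i\le n$, set
$$s_i=(8\mu_k)^i\alpha,\qquad A_i^*=\{s_i/2\le d(x,\cdot)\le3s_i\}.$$
Then
\begin{equation}\label{onlyone}
\text{each core not in $\cK$ meets at most one of the sets $A_i^*$.}
\end{equation}

Suppose that $\cro(f_\ep(E_1),f_\ep(E_2))\ge\tau$. We apply Lemma \ref{ringlemma} to these images and to the function $\sigma$ of Proposition \ref{discrete}. For $P_1$ and $P_2$ we take the disks $D_K$, $K\in\cK$. If $k<2$, we complete the pair with points outside these disks and the two continua.

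\emph{Step 2: the case $k\le1$.} Here $q=1$. Let $\rho=n^{-1}\sum_i\rho_{B(x,s_i)}$. By Lemma \ref{weights}(iii), every rectifiable path from $f_\ep(E_1)$ to $f_\ep(E_2)$ has $\ell\ge1$. By \eqref{onlyone}, the $n$ summands have disjoint supports apart from $P_1$ and $P_2$. So Lemma \ref{ringlemma}(i) gives
\begin{equation}\label{contra1}
1\lesssim n^{-1}+\ep.
\end{equation}

For the rest of the proof, $\cK=\{K,L\}$. We use the notation $N$ and $w$ of Section \ref{channels}, and we put
$$m=\min\{N(B(x,r)),\,N(Z\setminus B(x,R))\}\ge1.$$

\emph{Step 3: $q\lesssim m$.} We may assume that $q>4$. One of the sets $B(x,r)$ and $Z\setminus B(x,R)$ is covered by $m$ small sets, and it contains $E_j$ for $j=1$ or $j=2$. Let $Y$ be one of these small sets. For one of the two holes, say $K$, the distance $\delta=\dist(Y,K)$ is positive and at least $\min\{\diam Y,\diam K\}$. Cover whichever of $Y$ and $K$ has the smaller diameter by boundedly many balls $B(y,\delta/8)$ centered in it. If $C_0\ep<\delta/8$, then a set that meets both $Y$ and $O_{D_K}$ meets $B(y,\delta/4)$ and leaves $B(y,\delta/2)$ for one of these centers $y$.

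Let $\rho$ be the maximum of the weights $\rho_{B(y,\delta/4)}$ over all $Y$ and $y$. Then $\sum\rho^2\lesssim m$. An arc as in Lemma \ref{ringlemma}(ii) has a compact subarc whose preimage meets $E_j$, $O_{D_K}$, and $O_{D_L}$, by Proposition \ref{discrete}(ii). Hence the arc has $\ell\ge1$, and $1\lesssim q^{-1}(m+\ep)$. So $q\lesssim m$.

\emph{Step 4: use of the channel condition.} Let $A_i=\{s_i\le d(x,\cdot)\le\frac32s_i\}$. Let $T_i$ be the minimum of $N(F)$ over all continua $F\subseteq A_i$ with $\diam F\ge s_i/2$. Write $N^-(s)=N(B(x,s))$ and $N^+(s)=N(Z\setminus B(x,s))$. By \eqref{channel},
\begin{equation}\label{usechannel}
\min\{N^-(s),N^+(2s)\}\lesssim T_i\qquad\text{for }s=s_i/2\text{ and }s=2s_i.
\end{equation}
In particular, $m\lesssim T_i$.

The function $\psi(s)=N^-(s)-N^+(2s)$ is non-decreasing. So, with at most one exception, each index $i$ satisfies $\psi(2s_i)\le0$ or $\psi(s_i/2)\ge0$. Call such indices \emph{good}. Since $N(A_i)\le\min\{N^-(2s_i),N^+(s_i)\}$, inequality \eqref{usechannel} gives
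\begin{equation}\label{linear}
N(A_i)\lesssim T_i\qquad\text{for good }i.
\end{equation}

\emph{Step 5: weights along the channel.} Fix a good index $i$. On $A_i$ we have $w\le2s_i$, while $K$ and $L$ have diameter at least $7\Lambda s_n$. Cover $A_i$ by balls $B_y=B(y,w(y)/100)$, choosing each new center $y$ to maximize $w$ on the part of $A_i$ not yet covered. This gives a finite set of centers with $d(y,y')\ge\max\{w(y),w(y')\}/100$ for $y\ne y'$. Since $w$ is $1$-Lipschitz and $Z$ is doubling, we have:
\begin{itemize}
\item[($**$)] a set of centers in which $d(y,y')\le2\Lambda w(y)$ for all $y,y'$ has bounded cardinality.
\end{itemize}
By (S2) and ($**$), a small set contains boundedly many centers. By \eqref{linear}, the total number of centers is $\lesssim T_i$.

Suppose that $\rho_{B_y}(D)>0$ and $D\ne D_K,D_L$. By Lemma \ref{weights}(ii), $c_D$ meets $\ovl B(y,3w(y)/100)$, which lies in $A_i^*$. Both $K$ and $L$ span $[w(y),\Lambda w(y)]$ about $y$, so Lemma \ref{three} gives $c_D\subseteq B(y,\Lambda w(y))$. If also $\rho_{B_{y'}}(D)>0$, then
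$$d(y,y')\le\Lambda w(y)+\tfrac3{100}\big(w(y)+d(y,y')\big),$$
so $d(y,y')\le2\Lambda w(y)$. By ($**$), only boundedly many of the weights $\rho_{B_y}$ are positive at $D$. Therefore $\rho_i=T_i^{-1}\sum_y\rho_{B_y}$ satisfies
$$\sum_{D\ne D_K,D_L}\rho_i(D)^2\lesssim T_i^{-1}\lesssim m^{-1}.$$

Let $\gamma$ join $f_\ep(E_1)$ to $f_\ep(E_2)$, with $\int_\gamma\sigma\,ds<1$. The continuum $f_\ep^{-1}(\gamma)$ contains a continuum $F\subseteq A_i$ of diameter at least $s_i/2$. The balls $B_y$ are small and cover $F$, so $F$ meets at least $T_i$ of them. It is not contained in the double of any of them. By Lemma \ref{weights}(iii), $\sum_{D\cap\gamma\ne\emptyset}\rho_i(D)\ge1$.

Now let $\rho$ be the average of the $\rho_i$ over the good indices. Every rectifiable path from $f_\ep(E_1)$ to $f_\ep(E_2)$ has $\ell\ge1$. By \eqref{onlyone}, $\mass(\sigma,\rho)\lesssim(nm)^{-1}+\ep$. Lemma \ref{ringlemma}(i) and Step 3 give
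\begin{equation}\label{contra2}
1\lesssim n^{-1}+m\ep.
\end{equation}

The number $m$ does not depend on $\ep$. So both \eqref{contra1} and \eqref{contra2} fail if we first take $n$ large, depending only on $\tau$ and the data, and then take $\ep_0$ small.
\end{proof}

\section{Proofs of the uniformization theorems}\label{assembly}

\begin{proposition}\label{limit}
Let $(Z,X)$ be a planar pair satisfying \eqref{c2} and \eqref{c3}. Then there is a quasisymmetric embedding $f\colon Z\to\Sp$ that maps each hole onto a round circle. Its distortion function depends only on the data.
\end{proposition}

\begin{proof}
Choose $a_1,a_2,a_3\in X$ at mutual distances at least $\frac15\diam Z$. Normalize the maps $f_\ep$ by M\"obius maps so that they send the $a_i$ to three fixed points at mutual distances at least $1$. Let $X_0\subseteq X$ be a countable dense set containing the $a_i$. There are countably many holes, by Lemma \ref{three}. So along some sequence $\ep\to0$, the maps $f_\ep$ converge pointwise on $X_0$ to a map $f$, and for each hole $K$ the circles $\partial D_K$ converge to a circle or point $\Sigma_K$. All limits below are taken along this sequence.

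\emph{Small ratios.} Let $x,y,z\in X_0$ satisfy $0<d(x,y)\le d(x,z)/(20\lambda^2\Lambda_\tau)$. At least one point $a\in\{a_1,a_2,a_3\}$ satisfies both $d(x,a)\ge\frac1{10}\diam Z$ and $|f(z)-f(a)|\ge\frac12$. By (B), there are a path $E_1$ from $x$ to $y$ in $X\cap B(x,2\lambda d(x,y))$ and a path $E_2$ from $z$ to $a$ in $X\setminus B(x,d(x,z)/(10\lambda))$. These paths have positive distance from each hole. By Proposition \ref{discrete}(ii), they satisfy the hypothesis of Proposition \ref{key} for small $\ep$. In the limit,
$$|f(x)-f(y)|\,|f(z)-f(a)|\le\tau\,|f(x)-f(z)|\,|f(y)-f(a)|,$$
and so $|f(x)-f(y)|\le4\tau|f(x)-f(z)|$.

It follows that $f$ is uniformly continuous, and it extends to $Z$. Moreover, for each $\tau>0$ there is $\delta(\tau)>0$, depending only on $\tau$ and the data, such that for all $x,y,z\in Z$,
\begin{equation}\label{smallratio}
d(x,y)\le\delta(\tau)\,d(x,z)\quad\text{implies}\quad|f(x)-f(y)|\le\tau\,|f(x)-f(z)|.
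\end{equation}

\emph{Large ratios.} Suppose that $x\ne z$ and $d(x,y)\le t\,d(x,z)$. By (B) and doubling, there is a chain $x=y_0,\dots,y_k=y$ with steps of length at most $\frac12\delta(1)d(x,z)$, where $k$ is bounded in terms of $t$ and the data. Put $M_j=\max\{|f(y_j)-f(x)|,|f(y_j)-f(z)|\}$. One of $x$ and $z$ is at distance at least $\frac12d(x,z)$ from $y_j$, so \eqref{smallratio} gives $|f(y_{j+1})-f(y_j)|\le M_j$. Hence $M_{j+1}\le2M_j$, and
$$|f(x)-f(y)|\le2^k|f(x)-f(z)|.$$
Since $f$ is not constant, this shows that $f$ is injective. Together with \eqref{smallratio}, it shows that $f$ is quasisymmetric, quantitatively.

\emph{Roundness.} Let $K$ be a hole, let $p\in K$, and let $\tau>0$. Fix a path $E_2\subseteq X$ from $a_1$ to $a_2$. Put $R=\dist(p,E_2)$ and $r=R/\Lambda_\tau$, and let $\cK$ be the set that Proposition \ref{key} provides for $p$, $r$, $R$. Given $x\in X_0\cap B(p,r/\lambda)$, take a path $\alpha$ from $x$ to $p$ in $B(p,r)$ that lies in $X$ except for its endpoint.

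For small $\ep$, the set $f_\ep(E_2)$ misses $D_L$ for all $L\in\cK$, and $f_\ep(\alpha)$ misses $D_L$ for all $L\in\cK\setminus\{K\}$. Also $f_\ep(\alpha)$ starts outside $D_K$ and ends in it. Apply Proposition \ref{key} to the initial subpaths of $\alpha$ whose images stop before $D_K$. This gives $\dist(f_\ep(x),\partial D_K)\le4\tau$. Letting $\ep\to0$, then $x\to p$, and then $\tau\to0$, we find that $f(p)\in\Sigma_K$. Thus the Jordan curve $f(K)$ lies in $\Sigma_K$. So $\Sigma_K$ is a circle and equals $f(K)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{carpet}]
Necessity was proved in Section \ref{necessity}. For sufficiency, Section \ref{notation} gives a planar pair, and we take $f$ from Proposition \ref{limit}. If $Z$ is a carpet, then $f(Z)$ is a round carpet. In the other case, $f(X)$ is a domain by invariance of domain. Its boundary is $f(\partial X)$, whose components are points and round circles. So $f(X)$ is a circle domain.
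\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
For (a), it suffices to derive \eqref{c2} from \eqref{c1} and \eqref{c3}. Let $u(z)=\min\{1,\max\{0,2-d(x,z)/r\}\}$ and $\ep<r$. By $2$-homogeneity, an $\ep$-separated set has $\lesssim(r/\ep)^2$ points $v$ for which $u$ is non-constant on $B(v,\ep)$. Each of them contributes at most $(2\ep/r)^2$ to $\cE_\ep(u)$. The holes of diameter at most $r$ that meet $B(x,2r)$ lie in $B(x,3r)$, so by \eqref{packing} their contribution is bounded. By Lemma \ref{three}, only boundedly many larger holes meet $B(x,2r)$. Thus $\cE_\ep(u)\lesssim1$. The same argument applies to carpets.

For (b), suppose that $X$ is bounded and ALLC. Then $Z$ is compact and $X$ is LLC. By Proposition \ref{ALLCsep} the holes are uniformly relatively separated, and by Lemma \ref{sepchannel} the channel condition holds. Now (a) applies, and the quasisymmetric map preserves separation. Conversely, a circle domain with uniformly relatively separated circles is ALLC \cite[Proposition 3.7]{MW}, and this property is invariant.
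\end{proof}

\begin{remark}
Neither \eqref{c2} nor \eqref{c3} can be omitted from Theorem \ref{main}. The example of \cite[Theorem 1.6]{MW} satisfies \eqref{c1} and \eqref{c3}, and it has no quasisymmetric embedding in $\Sp$. On the other hand, remove from the plane two unit squares that face each other corner to corner at distance $\delta$, and view the result in $\Sp$. Conditions \eqref{c1} and \eqref{c2} hold uniformly in $\delta$. For a ball of radius $\sqrt\delta$ at the gap, the left side of \eqref{channel} is comparable to $\log(1/\delta)$, while $N(F)$ can be bounded. So no distortion bound independent of $\delta$ is possible, a phenomenon known from the planar theory \cite{Bonk,N2}.
\end{remark}

\section{Necessity of the packing condition}\label{sharp}

An Ahlfors $2$-regular space is \emph{$2$-Loewner} if the $2$-modulus of the paths joining two disjoint non-degenerate continua is bounded below by a positive decreasing function of their relative distance. We use three known facts about compact, connected, Ahlfors $2$-regular spaces.
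\begin{itemize}
\item A quasisymmetric homeomorphism between such spaces changes $2$-modulus by a bounded factor, and so it preserves the Loewner property \cite{Tys}.
\item Such a homeomorphism $g$ has a weak upper gradient $G$ with $\int_EG^2\lesssim\mathcal H^2(g(E))$ for all Borel sets $E$; this follows from the first fact and \cite[Theorem 1.1]{Wil}.
\item If such a space is $2$-Loewner, then it supports a weak $(1,p)$-Poincar\'e inequality for some $p<2$ \cite{HK,KZ}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{loewner}]
Let $f$ be as in Section \ref{necessity}, and let $Y=f(Z)$. We first show that $Y$ is Ahlfors $2$-regular; compare \cite[Section 4]{Mer}. Only the lower bound needs proof. Let $r<\frac1{10}\diam Z$, and define $s$ and $\delta_v$ as in the proof of Lemma \ref{neccap}, with $V$ maximal and $\ep$ small. The function
$$\frac1{s\ep}\sum_{v\in V\cap B(x,3r)}\delta_v\,\chi_{B(v,2\ep)}$$
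is admissible for the paths that join $B(x,r)$ to $Z\setminus B(x,2r)$. By the Loewner property, $s^2\lesssim\sum\delta_v^2$. The numbers $\delta_v$ are comparable to the radii of disjoint disks centered in $f(B(x,3r))$, and they tend to zero uniformly with $\ep$. Hence
$$\area f(\ovl B(x,3r))\gtrsim s^2\gtrsim\big(\diam f(B(x,3r))\big)^2.$$
By quasisymmetry, $Y$ is Ahlfors $2$-regular.

So $Y$ supports a weak $(1,p)$-Poincar\'e inequality with $p<2$, and $g=f^{-1}$ has a weak upper gradient $G$ as above. Fix a ball $B(x,r)$ in $Z$. For a hole $K\subseteq B(x,r)$, choose $z_K\in K$, and put $\delta_K=\diam f(K)$ and $B_K=Y\cap B(f(z_K),\delta_K)$. By quasisymmetry and regularity, the mean oscillation of $d(g(\cdot),z_K)$ on $B_K$ is $\gtrsim\diam K$. The Poincar\'e inequality gives
$$\diam K\lesssim\delta_K\Big(\delta_K^{-2}\int_{CB_K}G^p\Big)^{1/p}.$$
The enlarged balls $CB_K$ lie in $E=f(B(x,C'r))$ for some $C'\lesssim1$.

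The complementary disk bounded by $f(K)$ contains a round disk $D_K^*$ of diameter $\delta_K$ through $f(z_K)$, and these disks are disjoint. Let $M$ be the Hardy--Littlewood maximal operator of $\Sp$. The last inequality shows that $\diam K\lesssim\delta_K\,M(G^p\chi_E)^{1/p}$ everywhere on $D_K^*$. Since $M$ is bounded on $L^{2/p}$,
$$\sum_{K\subseteq B(x,r)}(\diam K)^2\lesssim\int_{\Sp}M(G^p\chi_E)^{2/p}\lesssim\int_EG^2\lesssim r^2.\qedhere$$
\end{proof}

\begin{remark}
Without the Loewner property, packing is not necessary for carpets. Raise the metric of the standard carpet to the power $\log8/\log9$. The result is Ahlfors $2$-regular, and by \cite{Bonk} it is quasisymmetrically equivalent to a round carpet. Yet every generation of holes contributes the same amount to the sum in \eqref{packing}.
\end{remark}

\section{Open questions}\label{questions}

\begin{question}
Do conditions \eqref{c1} and \eqref{c2} alone imply that $X$ embeds quasisymmetrically in $\Sp$, with holes that need not be round?
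\end{question}

\begin{question}
Our holes are pairwise disjoint, whereas the planar theorem of \cite{N1} allows tangent circles. Is there a version of Theorem \ref{carpet} for metric gaskets?
\end{question}

\begin{question}
Can \eqref{c2} be replaced by a condition on the continuous transboundary modulus when $X$ is Ahlfors $2$-regular and has uncountably many boundary components? Theorem \ref{HRthm} does this in the countable, separated case.
\end{question}

\end{document}
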